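\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\K}{\mathbb K}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\db}{\bar\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Holomorphic versus algebraic equivalence: the sharp range]{Holomorphic versus algebraic equivalence of real-algebraic CR manifolds: the sharp range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct germs of real-algebraic CR submanifolds of $\C^5$, of codimension four, that are biholomorphically but not algebraically equivalent. We prove that no such germs exist in lower dimension, in lower codimension, or when the generic CR orbit has codimension at most two. The construction also gives real-algebraic CR submanifolds that are formally but not biholomorphically equivalent.
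\end{abstract}

\maketitle

\section{Introduction}

The local classification of real submanifolds of complex space goes back to Poincar\'e \cite{Po}. For real-algebraic submanifolds one may ask that the equivalences be algebraic, and Webster \cite{We} found that this is automatic for Levi nondegenerate hypersurfaces. Whether biholomorphic equivalence of real-algebraic germs always implies algebraic equivalence was asked in \cite{BER00}, and a positive answer was conjectured in \cite{BMR}. In this paper we answer the question for CR submanifolds, and we find the exact range in which the answer is positive.

As in \cite{BER96}, a real-analytic submanifold is \emph{real-algebraic} if it lies in a real-algebraic set of the same dimension. Let $M\subset\C^N$ be a connected real-algebraic CR submanifold. Its \emph{orbit codimension} $c(M)$ is the codimension in $M$ of the local CR orbits of maximal dimension. Following \cite{M12}, $M$ has the \emph{Nash--Artin approximation property} if the following holds for all $p\in M$ and all real-algebraic sets $S\subset\C^{N+N'}$: any holomorphic germ $f\colon(\C^N,p)\to\C^{N'}$ whose graph over $M$ lies in $S$ agrees at $p$, to any prescribed order, with an algebraic germ whose graph over $M$ lies in $S$.

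The conjecture is known when $c(M)=0$ \cite{BER96,BMR}. For $c(M)>0$, it was proved at points in general position by Baouendi, Rothschild and Zaitsev \cite{BRZ}. Lamel and Mir \cite{LM} then proved it for holomorphically nondegenerate germs of constant orbit dimension. Mir \cite{M12} established the approximation property for every $M$ of constant orbit dimension, and conjectured it for all real-algebraic CR submanifolds \cite{M14}; the case $c(M)=0$ is in \cite{MMZ,MMZs}. Outside the CR category, Rond showed that the approximation property fails for some Bishop surfaces \cite{R20}, and he has announced surfaces in $\C^2$, necessarily CR singular, that are biholomorphically but not algebraically equivalent \cite{R26}.

Our first result disproves both conjectures for CR submanifolds. We write $\|x\|$ for the distance from $x\in\R$ to $\Z$.

\begin{Thm}\label{t:ex}
For every irrational $\alpha\in\R$ there are germs $(M,0)$ and $(M',0)$ of holomorphically nondegenerate real-algebraic generic submanifolds of $\C^5$, of codimension $4$ and orbit codimension $3$, such that:
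\begin{enumerate}
\item[(i)] they are formally equivalent;
\item[(ii)] they are biholomorphically equivalent if and only if
\begin{equation}\label{e:dio}
\inf_{n\ge1}\|n\alpha\|^{1/n}>0;
\end{equation}
\item[(iii)] they are not algebraically equivalent.
\end{enumerate}
There is also a pair satisfying {\rm(i)--(iii)} in $\C^6$, of codimension $5$, which is Levi nondegenerate at the origin.
\end{Thm}

Condition \eqref{e:dio} holds for $\alpha=\sqrt2$. So constant orbit dimension cannot be dropped from the theorems of \cite{LM,M12}, even for Levi nondegenerate germs. When \eqref{e:dio} fails, we get real-algebraic CR germs that are formally but not biholomorphically equivalent. Real-analytic germs of this kind were found by Kossovskiy and Shafikov \cite{KS}; we know of no earlier real-algebraic ones.

In the positive direction, we allow the orbit dimension to jump and assume no nondegeneracy.

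\begin{Thm}\label{t:app}
Every connected real-algebraic CR submanifold $M\subset\C^N$ with $c(M)\le2$ has the Nash--Artin approximation property.
\end{Thm}

\begin{Cor}\label{c:sharp}
Let $M\subset\C^N$ be a connected real-algebraic CR submanifold. Assume that $c(M)\le2$, or that $M$ has CR codimension at most $3$, or that $N\le4$. Then $M$ has the Nash--Artin approximation property, and any real-algebraic germ biholomorphically equivalent to a germ of $M$ is algebraically equivalent to it. Both conclusions fail if any one of the three bounds is raised by one.
\end{Cor}

Both theorems come from the foliation by complexified CR orbits, which has algebraic leaves but may be singular. For Theorem~\ref{t:ex} we build a foliation of $(\C^4,0)$ by curves whose leaf space is the quotient by an involution of $L\oplus L^{-1}$, where $L$ is a non-torsion flat line bundle on an elliptic curve. A Mittag-Leffler problem on this space has only transcendental solutions, and we encode it in a CR equivalence problem. Such bundles are the classical source of non-finitely generated rings \cite{Na,Za} and of small divisors \cite{Arn}. For Theorem~\ref{t:app} we show that a leaf space of dimension at most two admits no such behavior. This needs an extension of Ueda's pseudoconcavity theorem \cite{U} to arbitrary nodal curves with trivial normal bundle. We then conclude with Popescu's theorem, whose use in this subject originates in \cite{LM}.

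Section~\ref{s:prel} contains preliminaries. Sections~\ref{s:eq} and~\ref{s:ex} prove Theorem~\ref{t:ex}. Section~\ref{s:fol} studies foliations of codimension at most two, and Section~\ref{s:app} proves Theorem~\ref{t:app} and Corollary~\ref{c:sharp}.

\section{Preliminaries and notation}\label{s:prel}

\subsection{Algebraic functions}
A meromorphic germ is \emph{algebraic} if it is algebraic over the field of rational functions. If $y$ is a tuple of holomorphic germs vanishing at $0$, then $\C\{y\}$ is the ring of germs given by convergent series in $y$. We write $\C\{y\}(h)$ for the field generated by this ring and a tuple $h$.

\begin{Thm}[Popescu \cite{P}]\label{t:pop}
Consider a polynomial system in unknowns $(X,X')$ whose coefficients are real algebraic power series in $(x,x')$. Every real formal solution of the form $(X(x),X'(x,x'))$ agrees to any prescribed order with an algebraic solution of the same form.
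\end{Thm}

We use the Wronskian criterion in the following form.

\begin{Lem}\label{l:wr}
Let $\mathbb F$ be a field with a family of derivations. Elements $g_1,\dots,g_m$ are linearly dependent over the constants if and only if the iterated derivatives of $(g_1,\dots,g_m)$ do not span $\mathbb F^m$. A subfield stable under the derivations is linearly disjoint from the constants over its intersection with them.
\end{Lem}

\begin{proof}
The annihilator of the iterated derivatives is stable under the derivations. Its reduced echelon basis therefore has constant entries. These entries lie in every stable subfield containing the $g_i$.
\end{proof}

\subsection{CR orbits and first integrals}\label{ss:orb}
Let $(M,0)\subset\C^N$ be a real-algebraic generic germ, $c=c(M)$, and $\M\subset\C^N_Z\times\C^N_\zeta$ its complexification. Inside the field of meromorphic germs on $(\M,0)$, let $\A$ and $\bar\A$ be the fields of meromorphic germs in $Z$ and in $\zeta$. Put $\K=\A\cap\bar\A$.

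A \emph{chain} is a tuple $(Z_0,\zeta_1,Z_2,\dots,Z_{2j})$ in which each pair of neighbors lies in $\M$. Chains form an algebraic manifold. Near any $q\in M$ whose orbit has maximal dimension, the following hold (see \cite{BER96} and \cite[Sections 2 and 3]{LM}):
\begin{enumerate}
\item[(O1)] there is an algebraic submersion $\mathsf u$ to $\C^c$, real on $M$, whose fibers cut out the CR orbits;
\item[(O2)] for large $j$, the map sending a chain to $(Z_0,Z_{2j})$ is generically a submersion to $\{\mathsf u(Z_0)=\mathsf u(Z_{2j})\}$.
\end{enumerate}

\begin{Lem}\label{l:K}
\begin{enumerate}
\item[(i)] There are algebraically independent algebraic germs $h_1,\dots,h_c$ such that $\K=\{k\in\A: dk\wedge dh_1\wedge\dots\wedge dh_c=0\}$.
\item[(ii)] Suppose that $g\in\A$ is, on some open set near $q$, algebraic over the field generated by $Z$ and by holomorphic functions of $\mathsf u$. Then $g$ is algebraic over $\K(Z)$.
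\end{enumerate}
\end{Lem}

\begin{proof}
The complexified CR and anti-CR vector fields and their brackets span an algebraic meromorphic distribution on $\M$. Near $q$ it is $\ker d\mathsf u(Z)$. So the ratios of the Pl\"ucker coordinates of its projection to $\C^N_Z$ do not depend on $\zeta$. Hence $\ker d\mathsf u$ is spanned by algebraic vector fields meromorphic at $0$, and $\K$ is their field of constants in $\A$.

By Lemma~\ref{l:wr}, elements of $\A$ that are algebraically dependent over local functions of $\mathsf u$ are algebraically dependent over $\K$. Choose $N-c$ of the $Z_i$ that are generically coordinates on the leaves. They are algebraically independent over $\K$, and the other $Z_i$ are algebraic over them and $\C(\mathsf u)$. This proves (ii), and shows that $\K(Z)$ has transcendence degree $N-c$ over $\K$. The algebraic elements of $\A$ form a stable subfield. By linear disjointness, its intersection with $\K$ has transcendence degree $c$, which gives (i).
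\end{proof}

\section{A cohomological equation without algebraic solutions}\label{s:eq}

\subsection{Statement of the result}
Fix an irrational $\alpha\in\R$. Let $\wp$ be the Weierstrass function of the lattice $\Z+i\Z$, and put
\[
q(\theta)=\theta^3-\theta,\qquad R(\theta)=\tfrac12(5\theta^3-3\theta^5),\qquad \wp_0=\wp/\wp(\tfrac12).
\]
Let $\wp_1$ be a real multiple of $\wp'$ with $\wp_1^2=q(\wp_0)$. The points $0,\pm1$ are critical fixed points of $R$. Since $\wp_0(\alpha)>1$, there is a real $a<-1$ with $R(a)=\wp_0(\alpha)$. Put $J=\{-1,0,1,a\}$ and $\nu=\wp_1(\alpha)/q(a)$.

On $\C^4$, with coordinates $w=(s,t,\lambda_1,\lambda_2)$, set $\theta=t/s$, $\Pi=t^3-s^2t$, and
\begin{gather*}
p=R(\theta)+s\,q(\theta)^2(\theta-a),\\
r_1=s^3\lambda_1+\frac{\nu s^9}{t-as}\,\lambda_2,\qquad
r_2=\frac{s^{12}}{\Pi\,(t-as)}\,\lambda_2 .
\end{gather*}
Write $h=(p,r_1,r_2)$. The map $\Psi=(\theta,h)$ is real and birational, since $p$ is of degree one in $s$ for fixed $\theta$. Let $\D$ be the rational vector field $\partial/\partial\theta$ in the coordinates $\Psi$. It preserves homogeneity in $\lambda$.

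\begin{Pro}\label{p:eq}
There is a real rational function $u$ for which the equation
\begin{equation}\label{e:coh}
\D v=\D u
\end{equation}
has a solution $\hat v\in\R[[w]]$ with $\hat v(0)=0$, and such that:
\begin{enumerate}
\item[(i)] if \eqref{e:dio} holds, then $\hat v$ converges;
\item[(ii)] if \eqref{e:dio} fails, then \eqref{e:coh} has no solution in $\C\{w\}$;
\item[(iii)] equation \eqref{e:coh} has no algebraic solution in $\C\{w\}$.
\end{enumerate}
\end{Pro}

\subsection{Elliptic coordinates}
The function $P=s^6p=s^6R(t/s)+\Pi^2(t-as)$ is a polynomial, and
\[
P-js^6=(t-js)^2c_j\quad(j=0,\pm1),\qquad P-R(a)s^6=(t-as)c_a,
\]
with polynomials $c_j$. None of the $c_j$, $j\in J$, vanishes identically on one of the five lines $s=0$ and $t=j's$, $j'\in J$. For $j'=j$ this is seen on the part of highest degree. On the other lines, $P-R(j)s^6$ equals $t^7$ or $(R(j')-R(j))s^6$.

Let $\vartheta$ be the odd theta function. It is real on $\R$, has simple zeros on the lattice and no others, and satisfies
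\[
\vartheta(\sigma+1)=-\vartheta(\sigma),\qquad \vartheta(\sigma+i)=-e^{\pi-2\pi i\sigma}\vartheta(\sigma).
\]
Say that a meromorphic function has \emph{weight} $m$ if it has period $1$ and is multiplied by $e^{2\pi im\alpha}$ under $\sigma\mapsto\sigma+i$. The function $\phi(\sigma)=\vartheta(\sigma-\alpha)/\vartheta(\sigma)$ has weight $1$, and $\phi(\sigma)\phi(-\sigma)=\kappa(\wp_0(\sigma)-\wp_0(\alpha))$ for some $\kappa\neq0$.

Let $\sigma$ be any solution of $\wp_0(\sigma)=p(s,t)$, and define
\[
\xi=\phi(\sigma)(r_1+\wp_1(\sigma)r_2),\qquad \eta=\phi(-\sigma)(r_1-\wp_1(\sigma)r_2).
\]
These are linear forms in $\lambda$. Another choice of $\sigma$ at most exchanges $|\xi|$ and $|\eta|$.

\begin{Lem}\label{l:chart}
The coefficients of $\xi$ and $\eta$ are locally bounded on $\C^2_{s,t}\setminus\{0\}$. For every $\sigma_1\in\C$, there are points arbitrarily close to $0\in\C^2$ near which $\sigma$ can be chosen holomorphic, with value $\sigma_1$ at the point, so that $\lambda\mapsto(\xi,\eta)$ is holomorphic and invertible.
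\end{Lem}

\begin{proof}
Put $W=\wp_1(\sigma)s^9/\Pi$. Then $W^2=c_{-1}c_0c_1$, and
\[
\xi=s^3\phi(\sigma)\Big(\lambda_1+\frac{\nu s^6+W}{t-as}\lambda_2\Big),\qquad
\eta=s^3\phi(-\sigma)\Big(\lambda_1+\frac{\nu s^6-W}{t-as}\lambda_2\Big).
\]
Since $|\phi(\pm\sigma)|\le C(1+|p|)^{1/2}$, the factors $s^3\phi(\pm\sigma)$ are locally bounded. Near a point of $t=as$ we may take $\sigma$ holomorphic and equal to $\alpha$ on that line. Then $\phi(\sigma)$ and $\nu s^6-W$ vanish on the line. This proves boundedness.

The determinant of $\lambda\mapsto(\xi,\eta)$ is $-2\kappa c_aW$. If $\wp_0(\sigma_1)\notin R(J)\cup\{\infty\}$, take a generic point of the curve $P=\wp_0(\sigma_1)s^6$, which passes through $0$. Otherwise take a generic point of the corresponding one of the five lines. In both cases $c_aW\ne0$. The function $p-j$ vanishes to order $2$ along $t=js$ for $j=0,\pm1$, and $1/p$ vanishes to order $6$ along $s=0$. These orders are even, so $\sigma$ can be chosen holomorphic at the branch values too. The coefficients are then meromorphic and bounded, hence holomorphic.
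\end{proof}

\begin{Lem}\label{l:unique}
If $F\in\C\{w\}$ is homogeneous of degree $n$ in $\lambda$ and $\D F=0$, then $F$ is a constant multiple of $(\xi\eta)^{n/2}$ for even $n$, and $F=0$ for odd $n$.
\end{Lem}

\begin{proof}
Write $F=\sum_jF_j(s,t)r_1^jr_2^{n-j}$ with meromorphic germs $F_j$. Then $\D F_j=0$. The formulas
\[
s=\frac{p-R(\theta)}{q(\theta)^2(\theta-a)},\qquad t=\theta s
\]
express $s$ and $t$ as series in $1/\theta$ without constant term. They embed $\C\{s,t\}$ in $\C[p][[1/\theta]]$ and turn $\D$ into $\partial_\theta$. Hence $F_j\in\C(p)$.

It follows that $F=\sum_j\chi_j(\sigma)\xi^j\eta^{n-j}$, where $\chi_j$ is meromorphic of weight $n-2j$. By Lemma~\ref{l:chart}, $\chi_j$ has no pole. It is therefore bounded, hence constant. As $\alpha$ is irrational, it vanishes unless $n=2j$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:eq}}
Let $\sigma_0=1/4$, $p_0=\wp_0(\sigma_0)$ and $Q=P-p_0s^6$. Note that $p_0\notin R(J)$. For $n\geq1$, the function
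\[
\psi_n(\sigma)=\frac{\vartheta'(0)\,\vartheta(\sigma-\sigma_0+n\alpha)}{\vartheta(n\alpha)\,\vartheta(\sigma-\sigma_0)}
\]
has weight $-n$. Modulo the lattice its only pole is $\sigma_0$, which is simple with residue $1$. Put
\[
k_n=\psi_n(\sigma)\xi^n+\psi_n(-\sigma)\eta^n .
\]
This is a polynomial in $r_1,r_2$ whose coefficients are even elliptic functions of $\sigma$, real on $\R$. So $k_n$ is a real rational function of $h$, and $\D k_n=0$.

By partial fractions, the coefficients of $r_1$ and $r_2$ are real linear combinations of $s^3$ and of the $s^9/(t-js)$, $j\in J$. Moreover $(p_0-R(j))s^6$ is congruent modulo $Q$ to $P-R(j)s^6$, which is divisible by $t-js$. Hence there is a real polynomial $\mu(w)$, linear in $\lambda$, such that
\[
\mu\equiv\phi(\sigma_0)(r_1+\wp_1(\sigma_0)r_2)\pmod Q
\]
away from the five lines. The curve $Q=0$ meets these lines only at the origin. Set
\[
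v_n=\wp_0'(\sigma_0)\frac{\mu^n}{p-p_0}-k_n,\qquad
u=\wp_0'(\sigma_0)\frac{\mu}{(1-\mu)(p-p_0)} .
\]

By Lemma~\ref{l:chart}, $v_n$ is locally bounded off $\{Q=0\}$. Near a point of $Q=0$ other than the origin, choose $\sigma$ equal to $\sigma_0$ on the curve. Then $\xi\equiv\mu$ modulo $Q$, and both $\psi_n(-\sigma)$ and $\psi_n(\sigma)-\wp_0'(\sigma_0)/(p-p_0)$ are holomorphic. So $v_n$ has no pole there. Thus $v_n$ is a real polynomial, homogeneous of degree $n$ in $\lambda$, and $\hat v=\sum_{n\ge1}v_n$ solves \eqref{e:coh}.

Fix a large $T$. On the torus $|s|=1$, $|t|=T$, the function $p$ is bounded and stays away from $p_0$. So $|v_n|\le C^n/\|n\alpha\|$ there when $|\lambda|\le1$. By the maximum principle the same bound holds on the polydisc, which proves (i).

Now let $v\in\C\{w\}$ solve \eqref{e:coh}. By Lemma~\ref{l:unique}, its part of degree $n\ge1$ in $\lambda$ agrees with $v_n$ on $\{\eta=0\}$. Fix a small generic $(s,t)$ with $\im\sigma\notin\Z$. On the line $\eta=0$ of the $\lambda$-plane, parametrized by $\xi$, we get
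\begin{equation}\label{e:series}
u-v=\text{const}+\sum_{n\ge1}G(n\alpha)\,\xi^n,\qquad
G(x)=\frac{\vartheta'(0)\,\vartheta(x+\sigma-\sigma_0)}{\vartheta(\sigma-\sigma_0)\,\vartheta(x)} .
\end{equation}
The function $G$ has period $1$, and $|G(x)|$ is comparable to $1/\|x\|$ on $\R$. Convergence of \eqref{e:series} thus forces \eqref{e:dio}, which proves (ii).

If $v$ is algebraic, so is the series \eqref{e:series}. It then satisfies a linear differential equation with polynomial coefficients. Hence there is a nontrivial recurrence $\sum_jP_j(n)G((n+j)\alpha)=0$ for large $n$, with polynomials $P_j$. Divide by the highest power of $n$, and let $n\to\infty$ so that $n\alpha$ tends modulo $1$ to a generic $x\in\R$. We obtain $\sum_je_jG(x+j\alpha)\equiv0$ with constants $e_j$ not all zero. This is impossible, because the functions $G(x+j\alpha)$ have pairwise disjoint sets of real poles. This proves (iii). \qed

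\section{Proof of Theorem~\ref{t:ex}}\label{s:ex}

\subsection{Construction of the submanifolds}
We keep the notation of Section~\ref{s:eq}. For each $f\in\{s,t,\lambda_1,\lambda_2,u\}$ we can write
\[
f\circ\Psi^{-1}(\theta(w)+\epsilon,h(w))-f(w)=\frac{\epsilon A_1(w,\epsilon)}{A_0(w)+\epsilon A_2(w,\epsilon)}
\]
with real polynomials $A_i$ and $A_0\ne0$. Choose a real polynomial $B\neq0$ divisible by these five $A_0$, such that $B\D$ has polynomial coefficients, and such that $u$ is regular and $\Psi$ is an open embedding on $\Omega=\{B\ne0\}$. Put
\[
\delta=B^2,\qquad \Phi(w,\tau)=\Psi^{-1}(\theta(w)+\tau\delta(w),h(w)).
\]
Then $\Phi-w$ and $u\circ\Phi-u$ equal $\tau B(w)$ times real rational maps regular at the origin. In particular, near the origin, $\Phi(w,\tau)\in\Omega$ if and only if $w\in\Omega$. Also, for real $(x,\tau)$, the function
\[
\rho(x,\tau)=\im\big(u(\Phi(x,i\tau))-u(x)\big)
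\]
is rational, regular at the origin, and zero for $\tau=0$.

With parameters $b,y\in\R$ and $x\in\R^4$ near $0$, define in $\C_z\times\C^4_w$
\[
M=\big\{\big(b+iy,\ \Phi(x,iy^3)\big)\big\},\qquad
M'=\big\{\big(b+iy+i\rho(x,y^3),\ \Phi(x,iy^3)\big)\big\}.
\]
Both are images of rational embeddings, so they are real-algebraic. Both contain $\R^5$ and have tangent space $\C\times\R^4$ along it. They are invariant under real translations in $z$, so we may let $b$ be arbitrary. Over $\Omega$, the biholomorphism $T(z,w)=(z+u(w),w)$ maps $M$ to $M'$ and preserves the parameters $y$ and $x$.

On $M$ we have $h(w)=h(x)$ and $\theta(w)=\theta(x)+i\delta(x)y^3$. Let $V=\delta\D$, acting in $x$. The CR bundle of $M$ is spanned by
\begin{equation}\label{e:L}
X_1+iX_2=\partial_b+i\partial_y+\frac{3y^2}{1+iy^3\,\D\delta}\,V .
\end{equation}
Since $V$ and $\D\delta$ are polynomial, we find $[X_2,X_1]=6y(1+O(y))V$ near the origin. Three facts follow.
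\begin{enumerate}
\item[(a)] Over $\Omega$, the Levi forms of $M$ and $M'$ vanish exactly on $\R^5$. In particular both are holomorphically nondegenerate.
\item[(b)] The generic orbits are the level sets of $h$, so $c(M)=c(M')=3$.
\item[(c)] A holomorphic function that is real on an open piece of $M$ over $\Omega$ is locally a function of $h$.
\end{enumerate}

Both $\hat v\circ\Phi-\hat v$ and $u\circ\Phi-u$ vanish at $\tau=0$, and by \eqref{e:coh} they have the same $\tau$-derivative. So they are equal, and $\im\hat v(\Phi(x,i\tau))=\rho(x,\tau)$. Hence $(z+\hat v(w),w)$ is a formal equivalence from $M$ to $M'$. It converges under \eqref{e:dio}.

\subsection{Equivalences give solutions}
By Proposition~\ref{p:eq}, the next lemma completes the proof in $\C^5$.

\begin{Lem}\label{l:rigid}
Every biholomorphism $F\colon(M',0)\to(M,0)$ has the form
\[
F(z,w)=\big(e(w)z+f_0(w),\,g(w)\big)
\]
with $e(0)\ne0$, and $v=-f_0/e$ solves \eqref{e:coh}. In particular, $v$ is algebraic if $F$ is.
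\end{Lem}

\begin{proof}
Write $F=(f,g)$. A generic point of $\R^5$ lies over $\Omega$, and so does its image. By (a), $F$ maps $\R^5$ into $\R^5$. Along $\R^5$ the complex tangent spaces of $M$ and $M'$ are spanned by $\partial_z$. So $g_z=0$ on $\R^5$, hence identically. Thus $g=g(w)$ and $f_z(0)\ne0$.

Fix a small real $x^0\in\Omega$ with $g(x^0)\in\Omega$. Near $(-u(x^0),x^0)$, the map $F\circ T=(\tilde f,g)$ sends $M$ to $M$ and is real on $\R^5$. Let $\tilde y,\tilde x$ be the parameters of the image of the point with parameters $(b,y,x)$. Then
\[
\Psi(g(w))=\big(\theta(\tilde x)+i\delta(\tilde x)\tilde y^3,\ h(\tilde x)\big),\qquad w=\Phi(x,iy^3).
\]
So $\tilde y^3$ is a real-analytic function of $(x,y^3)$. On the other hand $\tilde y=\im\tilde f=\tilde f_z\,y+O(y^2)$, with $\tilde f_z\ne0$. Therefore
\begin{equation}\label{e:par}
\im\tilde f\big(b+iy,\Phi(x,iy^3)\big)=y\,\chi(x,y^3)
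\end{equation}
for some real-analytic $\chi$.

Differentiating in $b$ shows that $\tilde f_z$ is real on $M$. By (c) and the identity theorem, $f=e(w)z+f_0(w)$ with $\D e=0$. Now \eqref{e:par} reads
\[
\im(eu+f_0)\big(\Phi(x,iy^3)\big)=y\,\big(\chi(x,y^3)-e(x)\big).
\]
The exponents of $y$ are $0$ modulo $3$ on the left and $1$ modulo $3$ on the right. So both sides vanish, and (c) gives $\D(eu+f_0)=0$.
\end{proof}

\subsection{The Levi nondegenerate pair}
In the definitions of $M$ and $M'$, replace $y^3$ by $y^4$ and add a coordinate $z'=b'+iy^2$ with $b'\in\R$. The formal equivalence is the same as before. In \eqref{e:L}, the last term becomes $4y^3(1+iy^4\D\delta)^{-1}V$, and a term $2y\partial_{b'}$ is added. We find
\begin{gather*}
[X_2,X_1]=2\partial_{b'}+12y^2(1+O(y))V,\\
[X_2,[X_2,X_1]]=24y(1+O(y))V,\qquad [X_1,[X_2,X_1]]=O(y^2)V.
\end{gather*}
So $M$ is Levi nondegenerate at $0$. The same holds for $M'$, which is formally equivalent to it. Facts (b) and (c) persist. Over $\Omega$, the set $\R^6$ is the locus where brackets of length at most three fail to span four dimensions, and this replaces (a).

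As in Lemma~\ref{l:rigid}, an equivalence preserves $\R^6$, and its $w$- and $z'$-components do not depend on $z$. The $z'$-component shows that $\tilde y^2$ is a real-analytic function of $(b',x,y^2)$. Hence $\im\tilde f=y\,\chi(b',x,y^2)$, and $f=e(w)z+f_0(z',w)$ with $\D e=0$. Comparing even and odd powers of $y$ shows that $eu+f_0$ is real on $M$. By (c), $-f_0/e$ is again a function of $w$ that solves \eqref{e:coh}. This completes the proof of Theorem~\ref{t:ex}. \qed

\section{Algebraic foliations of codimension at most two}\label{s:fol}

\subsection{Statement of the key property}
Let $h=(h_1,\dots,h_c)$ be algebraically independent algebraic meromorphic germs at $0\in\C^N$. A \emph{first integral} is a meromorphic germ $k$ with $dk\wedge dh_1\wedge\dots\wedge dh_c=0$.

\begin{Pro}\label{p:key}
Let $c\le2$ and let $k$ be a first integral. There is a possibly empty tuple $y$ of algebraic holomorphic first integrals, vanishing at $0$, such that $k$ is algebraic over $\C\{y\}(h)$.
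\end{Pro}

\subsection{Neighborhoods of nodal curves}
The following alternative is due to Ueda \cite{U} for smooth curves. Koike \cite{Ko} proved pseudoconcavity for nodal curves whose dual graph is a tree, when the obstruction class below is nonzero on every component. We need the case of an arbitrary graph and an arbitrary nonzero class. For the first alternative on singular curves, see also \cite{UL}.

\begin{Pro}\label{p:ueda}
Let $C$ be a compact connected curve with only nodes in a complex surface, and assume that $\OO(C)|_C$ is trivial. Then either $C$ is the divisor of a holomorphic function near $C$, or $C$ has arbitrarily small neighborhoods with smooth strictly pseudoconcave boundary.
\end{Pro}

\begin{proof}
Cover $C$ by finitely many charts, so that each node has a neighborhood meeting only one of them. Choose local equations $w_j$ of $C$ such that $f_{jk}=\log(w_j/w_k)$ vanishes on $C$, say to order at least $n\geq1$. The cocycle $(f_{jk}/w_j^n)|_C$ defines a class in $H^1(C,\OO_C)$. If this class is zero, we can raise $n$ by multiplying the $w_j$ by units congruent to $1$ modulo $w_j^n$.

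Suppose that this never stops. Then the equations $w_j=\epsilon$ give deformations of $C$ to every order in $\epsilon$. The Douady space at $C$ has tangent space $H^0(C,\OO_C)=\C$, so it is a smooth curve. Its universal family maps isomorphically onto a neighborhood of $C$, which gives the first alternative. From now on we assume that the class is nonzero.

\emph{Step 1: an approximate fibration.}
Take a partition of unity $(\chi_k)$, and put
\[
\zeta=\log w_j-\sum_k\chi_kf_{jk},\qquad w=e^\zeta,\qquad L=-\log|w|.
\]
The function $w$ is globally defined. We have $\beta:=\db\zeta=w^n\gamma$, where $\gamma$ is a smooth $(0,1)$-form that vanishes near the nodes. Up to sign, $\gamma|_C$ represents our class.

Off $C$ we use logarithmic coordinates: $(z_j,\log w_j)$ in charts without nodes, and $(\log x_1,\log x_2)$ at a node, where $w_j=x_1x_2$. Patching the Euclidean metrics of these coordinates gives a Hermitian metric. Write $O_m$ for the tensors each of whose derivatives in these coordinates is bounded by $|w|^m$ times a power of $L$, up to a constant.

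A level set $F$ of $w$ is a compact connected surface, made of pieces of bounded size joined by cylinders of length $O(L)$. Its tangent planes are complex up to $O_n$. In particular, a $(2,0)$-form in $O_m$ restricts on $F$ to a form in $O_{m+n}$. We claim:
\begin{quote}
$(*)$ If $\psi\in O_m$ is a $2$-form with $\int_F\psi=0$ for all $F$, then $(i\partial\db g-\psi)|_F\in O_{m+n}$ for some $g\in O_m$, which is real if $\psi$ is.
\end{quote}
Indeed, $i\partial\db g|_F$ differs from a fixed multiple of the Laplacian of $F$ by an operator with coefficients in $O_n$. Solve the Laplace equation on each $F$ with mean zero. The surfaces $F$ have uniformly bounded geometry, area $O(L)$, and first eigenvalue at least a constant times $L^{-2}$. So elliptic estimates lose only powers of $L$. Transverse derivatives are estimated inductively, by differentiating the equation along lifts of $\partial_\zeta$ and $\partial_{\bar\zeta}$ that lie in $O_0$.

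We also need a $(1,0)$ vector field $v\in O_0$ with $v\zeta=1$ and $|\db v|=O(1/L)$. Take $w_j\partial_{w_j}$ in charts without nodes, and take
\[
\frac{\log|x_1|\,x_1\partial_{x_1}+\log|x_2|\,x_2\partial_{x_2}}{\log|x_1x_2|}
\]
at the nodes. These fields differ by $O(1/L)$ on overlaps, so patching and normalizing gives $v$. Since $v\zeta=1$, the values of $\db v$ are tangent to $F$ up to $O_n$. On the support of $\gamma$, the length of $v$ in an ordinary smooth metric is $O(1/L)$.

\emph{Step 2: the harmonic part of $\beta$.}
Note that $d\beta=\partial\beta$. By $(*)$ there is $g\in O_n$ such that $\beta'=\beta+\db g$ satisfies $d\beta'|_F\in O_{2n}$. By Stokes' theorem, for every $\varphi\in O_n$,
\begin{equation}\label{e:orth}
\int_F\db\varphi\wedge\bar\beta'\in O_{3n},\qquad \int_F\partial\varphi\wedge\beta'\in O_{3n}.
\end{equation}
Let $\|\cdot\|_F$ be the $L^2$ norm of the restriction to $F$. The support of $\gamma$ meets $F$ in bounded area, so $\|\beta\|_F=O(|w|^n)$. By \eqref{e:orth} and Stokes' theorem, $\|\db g\|_F$ and $\|\partial g\|_F$ are also $O(|w|^n)$.

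By Serre duality, some section of the dualizing sheaf of $C$ pairs nontrivially with $\gamma$. Extending it locally and patching gives a bounded $(1,0)$-form $\omega\in O_0$ with $d\omega|_F\in O_1$. Then
\[
\int_F\omega\wedge\beta'=\int_F\omega\wedge\beta+O_{n+1}=w^n(c_0+o(1)),\qquad c_0\ne0 .
\]
Since $\|\omega\|_F^2=O(L)$, there is $c_1>0$ with
\begin{equation}\label{e:low}
E:=\re\int_Fi\bar\beta'\wedge\beta'\ \ge\ c_1|w|^{2n}/L .
\end{equation}

\emph{Step 3: the mean Levi form.}
For a real function $t$, put $\mathcal L(t)=4\,i\partial\db t\wedge i\partial t\wedge\db t$. This form has the sign of the Levi form of the level sets of $t$. Let $\zeta'=\zeta+g$ and $t=\re\zeta'$. Then $2\partial t=\partial\zeta'+\bar\beta'$ and $i\partial\db t=\re(i\,d\beta')$. Comparing types gives
\[
\mathcal L(t)=-\re\Big[d\beta'\wedge\big(d\zeta'\wedge d\bar\zeta'+d\zeta\wedge\beta'+\bar\beta'\wedge d\bar\zeta\big)\Big]+O_{3n}.
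\]
In particular $\mathcal L(t)\in O_{2n}$. Integrate the three terms in the bracket along the fibers $F$, and call the results $I_\nu\,d\zeta\wedge d\bar\zeta$, $\nu=1,2,3$.

For the first term, expand $\zeta'=\zeta+g$. We have $\int_Fd\beta'=0$. The mixed terms are derivatives of $\int_Fg\,d\beta'$ and $\int_F\bar g\,d\beta'$, which lie in $O_{3n}$. So $I_1\in O_{3n}$.

For the second term, $I_2=\pm\int_F\iota_{\bar v}d\beta'\wedge\beta'+O_{3n}$, and
\[
\iota_{\bar v}d\beta'=-\partial(\beta'(\bar v))+\beta'(\partial\bar v).
\]
By \eqref{e:orth} and the properties of $v$, we get $I_2=O(E/L)$.

For the third term, $I_3=\int_F\iota_vd\beta'\wedge\bar\beta'+O_{3n}$, and
\[
\iota_vd\beta'=n\beta'+\db(vg-ng)+w^n\iota_v\partial\gamma-\partial g(\db v).
\]
The last two summands have norm $O(|w|^n/L)$ on $F$. By \eqref{e:orth} and \eqref{e:low}, we get $I_3=inE(1+O(L^{-1/2}))$.

We conclude that $\mathcal L(t)=\psi\wedge i\,d\zeta\wedge d\bar\zeta$ for a real $2$-form $\psi\in O_{2n}$ with $\int_F\psi=-nE(1+o(1))$.

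\emph{Step 4: conclusion.}
Let $\psi_0$ be, on each $F$, the constant multiple of the area form with the same integral as $\psi$. By \eqref{e:low}, its density is at most $-c_2|w|^{2n}/L^2$ for some $c_2>0$. Apply $(*)$ to $\psi_0-\psi$. We obtain a real $g_2\in O_{2n}$ with
\[
\mathcal L(t+g_2)=\psi_0\wedge i\,d\zeta\wedge d\bar\zeta+O_{3n},
\]
which is negative near $C$. Since $t+g_2=\log|w|+O_n$, its sublevel sets are the required neighborhoods.
\end{proof}

\subsection{Proof of Proposition~\ref{p:key}}
The case $c=0$ is trivial, so let $c\in\{1,2\}$.

\emph{Step 1: a flat model.}
Identify $(\C^N,0)$ algebraically with a germ $(X,o)$ of a smooth projective variety on which $h$ is rational. Let $K_0$ be the algebraic closure of $\C(h)$ in $\C(X)$. We use weak semistable reduction \cite{AK}: a surjective morphism of projective varieties with geometrically integral generic fiber becomes flat with reduced fibers, normal total space and smooth base, after an alteration of the base and a modification of the total space. By Serre's criterion, these properties survive any further smooth alteration of the base.

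We thus obtain the following data:
\begin{itemize}
\item a smooth projective variety $Y$ such that $\C(Y)/K_0$ is Galois, with group $\Gamma$ acting on $Y$;
\item a normal variety $\tilde X$, projective over $X$, with function field $\C(X)\otimes_{K_0}\C(Y)$;
\item a flat morphism $\tilde h\colon\tilde X\to Y$ with reduced fibers, which lifts $h$.
\end{itemize}
Let $X'$ be the normalization of $X$ in $\C(\tilde X)$. Choose $o'\in X'$ over $o$, with stabilizer $\Gamma_0$, so that $(X',o')/\Gamma_0=(X,o)$. The fiber $E\subset\tilde X$ over $o'$ is compact and connected.

\emph{Step 2: the leaf space.}
Let $x\in\tilde X$ be close to $E$. The fiber of $\tilde h$ through $x$ is reduced, so it has smooth points near $x$, joined to $x$ within the fiber. At such a point $\tilde h$ is a submersion, and $k=k_x\circ\tilde h$ for a meromorphic germ $k_x$ on $(Y,\tilde h(x))$. By the identity theorem, the same equality holds near $x$.

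Hence $j(x)=k_x$ is an open holomorphic map from a neighborhood of $E$ to a connected component $U$ of the \'etal\'e space of meromorphic germs on $Y$. Here $U$ is a complex manifold with a local biholomorphism $\iota\colon U\to Y$, and $k$ descends to $U$. The set $D=j(E)$ is compact, connected and analytic. It is the cluster set of $j$ at $o'$. The group $\Gamma_0$ acts on the \'etal\'e space and $j$ is equivariant, so $D$ is invariant.

It suffices to find holomorphic functions $y$ near $D$, vanishing on $D$ and algebraic over $\C(Y)$, such that $k$ is algebraic over $\C\{y\}(h)$. Indeed, such functions define holomorphic germs on $(X',o')$. The elementary symmetric functions $y'$ of their $\Gamma_0$-conjugates are algebraic holomorphic first integrals on $(X,o)$. By Weierstrass division, $\C\{y\}$ is integral over $\C\{y'\}$.

If $D=U$, then $U$ is a finite cover of $Y$ and $k$ is algebraic. If $D$ is a point, take for $y$ algebraic local coordinates on $Y$. It remains to treat the case where $c=2$ and $D$ is a curve. Blowing up $\Gamma$-orbits of points of $Y$ and changing base, we may assume that $D=\bigcup D_i$ has simple normal crossings. We distinguish three cases according to its intersection matrix.

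\emph{Step 3: the matrix has a positive eigenvalue.}
By the Perron--Frobenius theorem, there is an effective divisor $H$ supported on $D$ with $H\cdot D_i>0$ for all $i$. Write $h_1,h_2,k$ as quotients of sections of one line bundle $A$ near $D$, with a common denominator. The space of germs along $D$ of sections of $A^m$ has dimension at most
\[
\sum_{\nu\geq0}h^0(H,A^m(-\nu H))=O(m^2).
\]
So $h_1,h_2,k$ are algebraically dependent, and we take $y$ empty.

\emph{Step 4: the matrix is negative definite.}
By Grauert's theorem \cite{Gr}, $D$ contracts to a normal surface singularity. Isolated singularities are algebraic \cite[Theorem 3.8]{A69}, \cite{A68}, and so are their resolutions in dimension two. Hence $(U,D)\cong(V,D)$, where $V\to V_0$ is a resolution of an algebraic surface and $D$ is the fiber over a point $v_0$.

By Grothendieck's existence theorem, $\iota$ defines a morphism to $Y$ from the base change of $V$ to the completed local ring at $v_0$. Apply Artin approximation \cite[Theorem 1.12]{A69} to the functor of such morphisms, which is locally of finite presentation. After replacing $V_0$ by an \'etale neighborhood of $v_0$, we get an algebraic morphism $\iota'\colon V\to Y$ that agrees with $\iota$ to first order along $D$.

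Then $\iota'$ is \'etale along $D$. The local maps $\iota^{-1}\circ\iota'$ that fix $D$ glue to an isomorphism $(V,D)\to(U,D)$, under which $\iota$ becomes algebraic. An algebraic system of parameters $y$ of $(V_0,v_0)$ now has the required properties.

\emph{Step 5: the matrix is negative semidefinite and singular.}
There is a $\Gamma_0$-invariant effective divisor $H$ with support $D$ and $H\cdot D_i=0$ for all $i$. We first reduce to the case where $\OO(H)|_D$ is trivial. This is where the smoothness of $(X,o)$ is essential.

The image of $j^*H$ in $(X',o')$ is $\Gamma_0$-invariant. So a multiple of it comes from $(X,o)$, and is the divisor of a holomorphic germ $g$. Replace $H$ by that multiple. The bundle $\OO(H)$ is topologically trivial near $D$. Hence $j^*H-\operatorname{div}g$ is exceptional and numerically trivial over $(X',o')$. By the negativity lemma \cite[Lemma 3.39]{KM}, it is zero. Thus $j^*\OO(H)$ is trivial near $E$.

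Each $D_i$ is the image of a compact curve in $E$. After taking a further multiple, $\OO(H)$ is therefore trivial on each $D_i$. So $\OO(H)|_D$ is flat, with a holonomy character $\chi$ coming from the dual graph. A trivializing section of $j^*\OO(H)$ is flat on each irreducible component of $E$, so $j^*\chi$ is trivial. Hence $j$ lifts to the covering, defined by $\ker\chi$, of a neighborhood of $D$.

If $\chi$ has infinite image, the lift of $j$ sends $E$ onto a proper compact subcurve of the connected preimage of $D$. This subcurve is negative definite by Zariski's lemma, and Step 4 applies on the covering. Otherwise, after taking another multiple, $\OO(H)|_D$ is trivial.

In that case $H$ has local equations $w_l$ with $w_l/w_m=e^{f_{lm}}$ and $f_{lm}|_D=0$. Let $\nu$ be a common multiple of the multiplicities of $H$. The local covers $\tilde w_l^\nu=w_l$ glue by means of $e^{f_{lm}/\nu}$. Normalize, resolve minimally, and take a connected component. As in semistable reduction of curves, the $\tilde w_l$ define a reduced nodal curve $C$, and $\OO(C)|_C$ is trivial. Now apply Proposition~\ref{p:ueda}.

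Suppose that $C$ has pseudoconcave neighborhoods. By Andreotti's theorem \cite{An}, any three meromorphic functions on a connected pseudoconcave surface are algebraically dependent. So $k$ is algebraic over $\C(h)$.

Otherwise, taking a norm gives a holomorphic function $w$ near $D$ with zero set $D$. It is proper over a small disc, and by Stein factorization we may assume that its fibers are connected. By Remmert's proper mapping theorem, $k$ is algebraic over $\C\{w\}(h)$.

A generic fiber of $w$ is a smooth curve, immersed in $Y$ by $\iota$ with trivial normal bundle. The algebraic moduli space of maps from curves to $Y$ thus has a one-dimensional tangent space at this immersion. So the cycles $\iota_*(w^{-1}(\epsilon))$ move along an algebraic curve in the Chow variety of $Y$. Take a nonconstant rational function on that curve which is regular and zero at the cycle $\epsilon=0$. It defines a holomorphic function $y=y(w)$. This function is algebraic over $\C(Y)$, because the total space of the one-parameter family is generically finite over $Y$. Since $\C\{w\}$ is finite over $\C\{y\}$, the proof is complete. \qed

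\section{Proof of Theorem~\ref{t:app} and Corollary~\ref{c:sharp}}\label{s:app}

We may work at the origin. Straightening the intrinsic complexification algebraically, we may also assume that $M$ is generic, since in the normal directions it is enough to truncate Taylor series. We use the notation of Section~\ref{ss:orb}.

\subsection{An independence property}
The next lemma holds for every $c$. It adapts the algebraicity statements for CR ratios in \cite{MMZ,M12} to points where the orbit dimension jumps.

\begin{Lem}\label{l:ind}
If $f_1,\dots,f_m\in\A$ are algebraically independent over $\K(Z)$, then $f_1,\dots,f_m,\bar f_1,\dots,\bar f_m$ are algebraically independent over $\K(Z,\zeta)$ on $\M$.
\end{Lem}

\begin{proof}
Let $\B=\A\cap\bar\A(Z)$. The vector fields tangent to $\M$ that have rational coefficients and annihilate $Z$ preserve $\bar\A(Z)$. Their field of constants is $\A$. By Lemma~\ref{l:wr}, $\A$ and $\bar\A(Z)$ are linearly disjoint over $\B$. In the same way, $\bar\A$ and $\A(\zeta)$ are linearly disjoint over $\bar\B$. Hence $\bar\A(Z)\cap\A(\zeta)=\bar\B(Z)$. This gives $\B\subset\bar\B(Z)$ and, by conjugation, $\bar\B\subset\B(\zeta)$.

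Let $g\in\B$. Iterating these inclusions shows that $g(Z_{2j})$ is a rational function of the coordinates of a chain and of finitely many $g_i(Z_0)$, with $g_i\in\B$. By (O2), near a generic point we can choose a chain that ends at $Z$, depends algebraically on $Z$, and starts at a point depending only on $\mathsf u(Z)$. By Lemma~\ref{l:K}(ii), $g$ is algebraic over $\K(Z)$.

So the $f_i$ are algebraically independent over $\B$, hence over $\bar\A(Z)$, which contains $\K(Z,\zeta)$ and the $\bar f_i$. By conjugation, the $\bar f_i$ are algebraically independent over $\K(Z,\zeta)$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:app}}
Let $f$ be a holomorphic germ whose graph over $M$ lies in $S$. Let $m$ be the transcendence degree of $\K(Z,f)$ over $\K(Z)$. Finitely many elements of $\K$ suffice to write relations that exhibit this degree.

By Lemma~\ref{l:K}(i) and Proposition~\ref{p:key}, there are therefore a tuple $y$ of algebraic holomorphic elements of $\K$ vanishing at $0$, and a tuple $\Lambda$ of convergent series, such that $f$ has transcendence degree $m$ over $\C(Z,\lambda)$, where $\lambda=\Lambda(y(Z))$. The real and imaginary parts on $M$ of an algebraic holomorphic element of $\K$ extend to elements of the same kind. So we may assume that $y$ is real on $M$ and that $\Lambda$ has real coefficients.

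Let $I$, $J$ and $\mathfrak P$ be the ideals of polynomial relations on $\M$ of the tuples
\[
(Z,\lambda,f),\qquad (Z,\zeta,\lambda),\qquad (Z,\zeta,\lambda,f,\bar f).
\]
The conjugate ideal $\bar I$ consists of the relations of $(\zeta,\lambda,\bar f)$. Over the field $\C(Z,\zeta,\lambda)$, the ideal $I+\bar I$ defines a scheme of dimension $2m$. By Lemma~\ref{l:ind}, $\mathfrak P$ defines a subvariety of dimension at least $2m$ in it. Thus $\mathfrak P$ is a minimal prime over $I+\bar I+J$, and there are a polynomial $G\notin\mathfrak P$ and an integer $e$ with
\begin{equation}\label{e:min}
G\,\mathfrak P^e\subset I+\bar I+J .
\end{equation}

Parametrize $\M$ algebraically by $(Z,\chi)$, and introduce new variables $Y$. For generators $P$ of $I$ and $P'$ of $J$, consider the equations
\begin{align*}
P(Z,\Lambda(Y),f)&=\textstyle\sum_i(Y_i-y_i(Z))\,\mu_{P,i},\\
P'(Z,\zeta(Z,\chi),\Lambda(Y))&=\textstyle\sum_i(Y_i-y_i(Z))\,\mu_{P',i}.
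\end{align*}
They have a convergent solution that includes our $\Lambda$ and $f$. Regard all variables as real, and split the equations and the unknowns $f,\mu$ into real and imaginary parts. By Theorem~\ref{t:pop}, there are algebraic solutions agreeing with the given one to order $\ell$, in which $\Lambda^\ell$ is real and depends only on $Y$.

Now set $Y=y(Z)$, and also $\chi=0$ in the first group of equations. We obtain algebraic germs $f^\ell(Z)$ and $\lambda^\ell=\Lambda^\ell(y(Z))$, with $\lambda^\ell$ real on $M$. The tuple $(Z,\zeta,\lambda^\ell,f^\ell,\bar f^\ell)$ then annihilates $I+\bar I+J$ on $\M$. For large $\ell$ it does not annihilate $G$. By \eqref{e:min} it annihilates $\mathfrak P$, which contains the equations of $S$. So the graph of $f^\ell$ over $M$ lies in $S$. \qed

\subsection{Proof of Corollary~\ref{c:sharp}}
Let $d$ be the CR codimension of $M$, so that $c(M)\le d$. If $c(M)=d$, then $M$ is Levi flat and has constant orbit dimension, and \cite[Theorem 1.1]{M12} gives the approximation property. If $d\le3$ and $c(M)<d$, then Theorem~\ref{t:app} applies. If $N\le4$, then either $d\le3$, or $M$ is totally real and $c(M)=d$. This proves the approximation property in all cases.

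Let $F\colon(M,p)\to(M',p')$ be a biholomorphism. Let $S'\supset M'$ be a real-algebraic set of the same dimension as $M'$. Approximate $F$ by algebraic biholomorphisms $F^\ell$ sending $M$ into $S'$. Choose a real-analytic germ at $p'$ that vanishes on the other analytic components of $S'$ but not identically on $M'$. For large $\ell$ it does not vanish identically on $F^\ell(M)$. Hence $F^\ell(M)=M'$ as germs.

Finally, the pair in $\C^5$ given by Theorem~\ref{t:ex} for $\alpha=\sqrt2$ has $c(M)=3$ and $d=4$. It violates the second conclusion, and therefore also the first. \qed

\end{document}
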